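\documentclass[11pt]{amsart}
\usepackage{enumerate}
\usepackage{a4wide}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ha}{\mathbb{H}}
\newcommand{\Oc}{\mathbb{O}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\s}[1]{\mathsf{#1}}
\newcommand{\II}{I\!I}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ric}{Ric}
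\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Nash embeddings and totally geodesic submanifolds]{Nash embeddings and totally geodesic submanifolds of positively curved spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C20, Secondary 53C40, 53C42}
\keywords{Totally geodesic, positive curvature, isometric embeddings}

\begin{abstract}
We prove that every closed $k$-dimensional manifold of positive sectional curvature is isometric to a totally geodesic submanifold of a positively curved sphere of dimension $O(k^2)$. The same holds for any strict lower bound on the sectional curvature. We also construct examples of small codimension. The four projective planes are totally geodesic in positively curved spheres of dimensions $4$, $7$, $13$ and $25$, which are the least possible, and $\s{S}^7$ has a positively curved metric with a totally geodesic $\R\s{P}^3$. The last example answers a question of Olmos and Rodr\'iguez-V\'azquez.
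\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

In 1956, John Nash \cite{nash} showed that every closed Riemannian manifold is isometric to a submanifold of a Euclidean space whose dimension depends only on the dimension of the manifold. All the intrinsic curvature is then carried by the second fundamental form. At the other extreme lie totally geodesic submanifolds, whose curvature is that of the ambient space. In positive sectional curvature they are subject to strong restrictions. Frankel \cite{frankel} proved that two of them must meet if their dimensions add up to at least the ambient dimension. Wilking's connectedness theorem \cite[Theorem~1]{wilking} states that
\begin{equation}
\label{eq:wilking}
N^k\hookrightarrow M^n \quad\text{is $(2k-n+1)$-connected}
\end{equation}
whenever $N$ is a closed embedded totally geodesic submanifold of a closed positively curved manifold $M$. These results are basic tools in the study of positively curved manifolds with symmetry.

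In this article we determine which closed Riemannian manifolds are totally geodesic in positively curved spheres. We also give examples in the least codimension that \eqref{eq:wilking} allows.

Until now, the supply of totally geodesic submanifolds in positive curvature has come from Lie groups. Apart from fixed-point sets, there are the embeddings of certain Aloff--Wallach and Eschenburg spaces in $13$-dimensional biquotients studied by Taimanov \cite{taimanov} and by Dearricott and Eschenburg \cite{dearricott}. When the ambient space is a sphere the supply is very small: for instance, the fixed-point set of a torus action is a homology sphere. Olmos and Rodr\'iguez-V\'azquez \cite{ORV}, while classifying the totally geodesic submanifolds of Hopf-Berger spheres, discovered a totally geodesic $\R\s{P}^2$ in a positively curved $\s{S}^7$, and a totally geodesic $\R\s{P}^3$ in a positively curved $\s{S}^{11}$. They knew of no earlier real projective spaces of this kind. Our first theorem shows that, once the codimension is large enough, the only restriction is the one imposed by the Gauss equation. Throughout, $\s{S}^n$ is the standard smooth sphere, metrics are $C^\infty$, submanifolds are closed and embedded, and
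\[ n_k:=\max\{k^2+5k+5,\;20k+1\}. \]

\begin{maintheorem}
\label{th:A}
Let $N$ be a closed Riemannian manifold of dimension $k\ge2$, let $\kappa\in\R$, and let $n\ge n_k$. Then, the following are equivalent:
\begin{enumerate}[i)]
\item $N$ has sectional curvature greater than $\kappa$.
\item $N$ is isometric to a totally geodesic submanifold of $(\s{S}^n,g)$, for some metric $g$ with sectional curvature greater than $\kappa$.
\end{enumerate}
Moreover, the diameter of $g$ can be taken arbitrarily small.
\end{maintheorem}

Here $N$ carries the induced Riemannian metric; the embedding need not preserve distances. For $\kappa=0$, Theorem~\ref{th:A} says that classifying the totally geodesic submanifolds of positively curved spheres is the same problem as classifying all closed positively curved manifolds, and that a single sphere suffices for each $k$. For example, each of the infinitely many positively curved Aloff--Wallach spaces \cite{aloff} is totally geodesic for some positively curved metric on $\s{S}^{141}$. The theorem applies equally to the metrics on $\s{S}^2\times\s{S}^2$ and on exotic spheres announced in \cite{brendle,HLY}, although nothing below depends on those preprints. For $\kappa<0$, it places every closed Riemannian manifold in an almost non-negatively curved sphere.

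The construction is compatible with other curvature conditions and with symmetry. Recall that $\Ric_j>0$ means that $\sum_{i=1}^j\sec(v,e_i)>0$ for all orthonormal vectors $v,e_1,\dots,e_j$. In dimension $k$ this condition is empty for $j=k$.

\begin{maintheorem}
\label{th:B}
Let $N$ be a closed Riemannian manifold of dimension $k\ge2$, and let $\kappa\in\R$. In each of the following cases, $N$ is isometric to a totally geodesic submanifold of $(\s{S}^n,g)$ with $g$ as indicated.
\begin{enumerate}[i)]
\item If $n\ge n_k$ and the curvature operator of $N$ is greater than $\kappa$, then so is that of $g$.
\item If $n\ge n_k$, $1\le j\le k$, and $N$ has $\Ric_j>0$, then $g$ has $\Ric_j>0$.
\item If $N$ has $\sec>\kappa$ and $n$ is sufficiently large, depending on $N$, then $g$ has $\sec>\kappa$ and the action of $\Isom(N)$ extends to an isometric action on $(\s{S}^n,g)$.
\end{enumerate}
\end{maintheorem}

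In particular, every closed Riemannian surface is totally geodesic for some metric with $\Ric_2>0$ on $\s{S}^{41}$. Also, every homogeneous space of positive curvature is an extrinsically homogeneous totally geodesic submanifold of a positively curved sphere.

Let us turn to small codimension. By \eqref{eq:wilking}, a totally geodesic $N^k$ in a positively curved $\s{S}^n$ is a homotopy sphere unless $n\ge\lceil 3k/2\rceil+1$. The projective planes attain this bound.

\begin{maintheorem}
\label{th:C}
Let $\F\in\{\R,\C,\Ha,\Oc\}$ and $d=\dim_\R\F$. Then, $\s{S}^n$ admits a metric of positive sectional curvature with a totally geodesic submanifold diffeomorphic to $\F\s{P}^2$ if and only if $n\ge3d+1$. In this case, the submanifold can be taken to carry the symmetric metric and to be an orbit of the group in Table~\ref{table:planes}, acting isometrically on the sphere.
\end{maintheorem}

\begin{table}[h]
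\renewcommand{\arraystretch}{1.2}
\centering
\begin{tabular}{|l|cccc|}
\hline
Submanifold & $\R\s{P}^2$ & $\C\s{P}^2$ & $\Ha\s{P}^2$ & $\Oc\s{P}^2$\\ \hline
Smallest sphere & $\s{S}^4$ & $\s{S}^7$ & $\s{S}^{13}$ & $\s{S}^{25}$\\
Group & $\s{SO}_3$ & $\s{SU}_3$ & $\s{Sp}_3$ & $\s{F}_4$\\ \hline
\end{tabular}
\medskip
\caption{Totally geodesic projective planes in positively curved spheres.}
\label{table:planes}
\end{table}

The first three pairs have singular models: $\C\s{P}^2/\Z_2$, $\Ha\s{P}^2/\s{U}_1$ and $\Oc\s{P}^2/\s{Sp}_1$ are spheres whose singular sets are projective planes, see \cite{atiyah}. We know of no earlier closed positively curved manifold with $\Oc\s{P}^2$ as a proper totally geodesic submanifold.

Olmos and Rodr\'iguez-V\'azquez observed that \eqref{eq:wilking} excludes $\R\s{P}^k$ from a positively curved $\s{S}^7$ when $k\ge4$, and they asked whether $\R\s{P}^3$ can occur, see \cite[Section~1]{ORV}. It does.

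\begin{maintheorem}
\label{th:D}
For every $n\ge7$, the sphere $\s{S}^n$ admits a metric of positive sectional curvature with a totally geodesic submanifold diffeomorphic to $\R\s{P}^3$.
\end{maintheorem}

By \eqref{eq:wilking} this fails for $n\le5$. We do not know what happens for $n=6$. Nor do we know whether $n_k$ can be replaced by a linear function of $k$, or whether Theorem~\ref{th:A} holds with non-strict inequalities.

All four theorems rest on one notion. We call a submanifold $N$ of Euclidean space \emph{acute} if each normal curvature vector $\II(X,X)$ makes an acute angle with every chord of $N$ issuing from its base point, in a non-degenerate way (see Subsection~\ref{subsect:acute}). An acute submanifold lies on a convex hypersurface which is nearly conical in the directions normal to $N$. The large curvature of these cones pays for a change of the metric that removes the second fundamental form of $N$. Along the way, the curvature of the planes parallel to $N$ is bounded below, up to a small error, by a convex combination of the curvature of $N$ and that of the hypersurface. To produce acute embeddings, we wind a Nash embedding around a very small Clifford torus with randomly chosen radii.

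Several earlier ideas enter this argument. The closest result concerns codimension one: a convex boundary can be made totally geodesic while keeping positive curvature, see Reiser and Wraith \cite[Corollary~E]{reiser} and the references there. This goes back to Perelman's gluing theorem \cite{perelman}, and the proof in \cite{reiser} also bounds tangential curvatures by a convex combination. In higher codimension, metrics can be glued along a submanifold when they agree there to first order, see Dyatlov \cite[Lemma~4.3]{dyatlov} and B\"ar and Hanke \cite{baer}. Such gluings cannot change the second fundamental form, but we borrow their slowly varying cut-off functions. Ghomi \cite{ghomi} characterized the submanifolds that lie on smooth ovaloids, and Subsection~\ref{subsect:hypersurface} is a variant of this kind of extension. Finally, composing with a small Clifford torus is a classical way to shrink an isometric immersion, see \cite{gromovtwisted} for recent developments.

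Section~\ref{sect:prelim} fixes the notation and introduces acute submanifolds. In Section~\ref{sect:deformation} we prove the deformation result (Theorem~\ref{th:deformation}). In Section~\ref{sect:embeddings} we construct acute isometric embeddings (Propositions~\ref{prop:clifford} and~\ref{prop:equivariant}) and deduce Theorems~\ref{th:A} and~\ref{th:B}. Section~\ref{sect:projective} treats projective spaces and contains the proofs of Theorems~\ref{th:C} and~\ref{th:D}.

\section{Preliminaries}
\label{sect:prelim}

\subsection{Curvature tensors}
\label{subsect:curvature}
We regard an algebraic curvature tensor $R$ on a vector space $V$ as a quadratic form on $\Lambda^2V$, with $R(v\wedge w)=\ip{R(v,w)w}{v}$. It is determined by its values on decomposable bivectors. A symmetric bilinear map $B$ from $V$ to a Euclidean space defines the algebraic curvature tensor
\[ B^\wedge(v\wedge w)=\ip{B(v,v)}{B(w,w)}-|B(v,w)|^2. \]
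The Gauss equation says that the curvature tensor of a submanifold is the restriction of the ambient one plus $\II^\wedge$. For real-valued forms we use two facts, both clear after diagonalization. If $B\ge B'\ge0$, then $B^\wedge\ge (B')^\wedge$. If $B=B_1\oplus B_2$ on $V_1\oplus V_2$, then
\begin{equation}
\label{eq:blocks}
B^\wedge=B_1^\wedge\oplus(B_2\otimes B_1)\oplus B_2^\wedge\quad\text{on}\quad \Lambda^2V_1\oplus(V_2\otimes V_1)\oplus\Lambda^2V_2.
\end{equation}

Let $D$ be the usual derivative in Euclidean space, and let $\bar g=\ip{\cdot}{\cdot}+h$ be another Riemannian metric, with Levi-Civita connection $D+\Gamma$ and curvature tensor $\bar R$. Put $D^2h(v,w;\cdot,\cdot)=D_vD_wh$. The coordinate formulas for the connection and the curvature read
\begin{equation}
\label{eq:coordinates}
2\bar g(\Gamma(v,w),e)=D_vh(w,e)+D_wh(v,e)-D_eh(v,w),\qquad \bar R=L(D^2h)-\Gamma^\wedge,
\end{equation}
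where $\Gamma^\wedge$ is formed with $\bar g$, and $L(T)$ is the algebraic curvature tensor given by
\[ L(T)(v\wedge w)=T(v,w;v,w)-\tfrac12T(v,v;w,w)-\tfrac12T(w,w;v,v). \]
If $\Theta\in S^2V_2^*\otimes S^2V_1^*$, then $L(-2\Theta)$ is $\Theta$ itself, regarded as a quadratic form on $V_2\otimes V_1$ and extended by zero to the other summands in \eqref{eq:blocks}. Norms, gradients and Hessians are Euclidean unless we say otherwise.

\subsection{Tubular neighborhoods}
Let $N$ be a closed submanifold of $\R^{n+1}$, with normal bundle $\nu N$, second fundamental form $\II$, shape operators $A_y$, and curvature tensor $R^N=\II^\wedge$. A point near $N$ is uniquely of the form $p+y$, with $p\in N$ and $y\in\nu_pN$ small. We put $r=|y|$ and $\hat y=y/r$. At $p+y$ we split vectors as $v=v^\top+v^\perp$ according to $\R^{n+1}=T_pN\oplus\nu_pN$. The letters $X,Y$ denote vectors of $T_pN$, the letter $\xi$ denotes a vector of $\nu_pN$, and $\xi^\circ$ is the component of $\xi$ orthogonal to $y$. For a bivector $\omega$, we denote by $\omega^\top$ its component in $\Lambda^2T_pN$, and by $\omega^\circ$ its component in $(\nu_pN\ominus\R y)\otimes T_pN$.

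\begin{lemma}
\label{lemma:hessian}
Let $F\colon\nu N\to\R$ be smooth off the zero section, and suppose that its restriction $F_p$ to each fiber is positively homogeneous of degree one. Regard $F$ as a function near $N$. Then, at $p+y$ with $y\ne0$, we have $\nabla F=\nabla F_p(y)+O(r)$ and, for $v=X+\xi$,
\[ \Hess F(v,v)=\Hess F_p(\xi,\xi)-\ip{\II(X,X)}{\nabla F_p(y)}+O(r|X|^2+|X||\xi|). \]
\end{lemma}
\begin{proof}
The fibers are affine subspaces, so the derivatives in normal directions are those of $F_p$. Let $p(s)$ be the geodesic of $N$ with $p(0)=p$ and $(\Id-A_y)p'(0)=X$. Extend $y$ and $\xi$ to parallel normal fields along it. The curve $z(s)=p(s)+y(s)$ has $z'(0)=X$ and $z''(0)=\II(X,X)+O(r|X|^2)$. By homogeneity, $(F\circ z)'(0)=O(r|X|)$ and $(F\circ z)''(0)=O(r|X|^2)$. This gives the gradient, and also $\Hess F(X,X)=(F\circ z)''(0)-dF(z''(0))$. Finally, $dF_{z(s)}(\xi(s))$ is homogeneous of degree zero in $y$, so its derivative is $O(|X||\xi|)$. Since $\xi'(0)=O(|X||\xi|)$, we get $\Hess F(X,\xi)=O(|X||\xi|)$.
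\end{proof}
In particular, since $\nabla r=\hat y$,
\begin{equation}
\label{eq:hessr}
\Hess r(v,v)=|\xi^\circ|^2/r+O(|v|^2),\qquad \Hess r^2(v,v)=2|\xi|^2+O(r|X||v|).
\end{equation}

\subsection{Acute submanifolds}
\label{subsect:acute}
For $p\in N$, consider the subset of $\nu_pN$ given by
\[ Z_p=\left\{\frac{2(q-p)^\perp}{|q-p|^2}: q\in N\setminus\{p\}\right\}\cup\{\II(Y,Y):Y\in T_pN,\ |Y|=1\}. \]
If $q=\exp_p(sY)$ with $|Y|=1$ and $s\to0$, the first expression tends uniformly to $\II(Y,Y)$. Hence, the union of the sets $Z_p$ is a compact subset of $\nu N$. Given $\lambda\ge0$, we say that $N$ is \emph{$\lambda$-acute} if
\[ \ip{\II(X,X)}{z}>\lambda\,|\II(X,X)|\qquad\text{for all $p\in N$, $X\in T_pN\setminus\{0\}$ and $z\in Z_p$}. \]
We say \emph{acute} for $0$-acute.

\begin{remark}
\label{rem:acute}
By compactness, a $\lambda$-acute submanifold is $\lambda'$-acute for some $\lambda'>\lambda$. It remains $\lambda$-acute if we add coordinates to the ambient space. Moreover, suppose that an immersion $f$ of a closed manifold satisfies
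\[ \ip{\II(X,X)}{f(q)-f(p)}>\lambda\,|\II(X,X)|\,|f(q)-f(p)|^2 \]
for some $\lambda>0$, all $p\ne q$ and all unit vectors $X$ at $p$. Then, $f$ is injective, and $\ip{\II(X,X)}{z}\ge2\lambda|\II(X,X)|>0$ on $Z_p$. Thus, $f$ is a $\lambda$-acute embedding.
\end{remark}

\section{From acute submanifolds to totally geodesic submanifolds}
\label{sect:deformation}
This section is devoted to the following result.

\begin{theorem}
\label{th:deformation}
Let $\lambda>0$, and let $N\subset\R^{n+1}$ be a $\lambda$-acute submanifold of codimension at least two, invariant under a compact group $\s{G}\subset\s{O}_{n+1}$. Then, there is a constant $C>0$ with the following property. For every sufficiently small $\tau>0$ there exist a $\s{G}$-invariant closed convex hypersurface $\Sigma\supset N$, with principal curvatures greater than $\lambda$, and a $\s{G}$-invariant Riemannian metric $\bar g=\ip{\cdot}{\cdot}+h$ on $\R^{n+1}$, such that:
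\begin{enumerate}[i)]
\item The support of $h$ lies in a tube $\mathcal U=\{r<r_1\}$ with $r_1\le\tau$. In $\mathcal U$ we have $|h|\le Cr$, $|Dh|\le C$, and $|D_Xh|\le Cr|X|$ for $X\in T_pN$.
\item $N$ is totally geodesic in $(\Sigma,\bar g)$.
\item At each point of $\Sigma\cap\,\mathcal U$ there is $\chi\in[0,1]$ such that the curvature tensor of $(\Sigma,\bar g)$ satisfies, for all $\omega\in\Lambda^2T\Sigma$,
\begin{equation}
\label{eq:main}
R^\Sigma(\omega)\ge(1-\chi^2)R^N(\omega^\top)+(\chi^2\lambda^2-C\tau)|\omega^\top|^2+\frac{1}{C\tau}|\omega-\omega^\top|^2.
\end{equation}
\end{enumerate}
\end{theorem}

Notice that $\Sigma$ is diffeomorphic to $\s{S}^n$, that $\bar g$ induces the original metric on $N$, and that the curvature operator of $(\Sigma,\bar g)$ is greater than $\lambda^2$ outside $\mathcal U$.

In the proof, the positive constants $c$ and $C$, and those implied by $O(\cdot)$, may change from line to line. They depend only on $N$, $\lambda$ and the choices made in Subsection~\ref{subsect:cones}. In particular, they do not depend on $\tau$, which is always assumed to be small, nor on any later choice.

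\subsection{A field of convex cones}
\label{subsect:cones}
Fix $\lambda_1>\lambda$ such that $N$ is $\lambda_1$-acute, and put
\[ \mathcal C_p=\{\mu\in\nu_pN:\ip{\mu}{z}>\lambda_1|\mu|\text{ for all }z\in Z_p\}. \]
Each $\mathcal C_p$ is a convex cone that does not contain $0$. Their union is open in $\nu N$, because the union of the sets $Z_p$ is compact. By hypothesis, $\mathcal C_p$ contains $\II(X,X)$ for every unit $X\in T_pN$. Hence, it contains the average $H_p$ of these vectors, which is the mean curvature vector. Every $\mu\in\mathcal C_p$ satisfies
\begin{equation}
\label{eq:cone}
\ip{\mu}{q-p}\ge\tfrac{\lambda_1}{2}|\mu||q-p|^2\ \text{ for all $q\in N$},\qquad A_\mu>\lambda_1|\mu|\Id,\qquad \ip{H_p}{\mu}>\lambda_1|\mu|.
\end{equation}

\begin{lemma}
\label{lemma:phi}
There is a $\s{G}$-invariant function $\varphi\colon\nu N\to\R$, smooth off the zero section and positively homogeneous of degree one on each fiber, such that for every unit vector $y\in\nu_pN$:
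\begin{enumerate}[i)]
\item The Hessian of $\varphi_p$ at $y$ is positive definite on $\nu_pN\ominus\R y$.
\item $\varphi_p(y)\Id+A_y$ is positive definite.
\item The vector $\mu(y):=-\nabla\varphi_p(y)$ belongs to $\mathcal C_p$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $p$. The convex hull of $\{\II(X,X):X\in T_pN,\ |X|=1\}$ is a compact subset of the open convex set $\mathcal C_p$. Hence, it lies in the interior of a convex body $Q\subset\mathcal C_p$ with smooth boundary of positive Gauss curvature. The support function $\varphi_p(y)=\max_{\mu\in Q}\ip{-\mu}{y}$ has the three properties, since $-\nabla\varphi_p(y)\in\partial Q$. These properties are open, so in an orthogonal trivialization of $\nu N$ the same function works on all nearby fibers. They are also preserved by convex combinations. Thus, we may patch with a partition of unity on $N$ and then average over $\s{G}$.
\end{proof}

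Put $\ell(p,y)=\ip{H_p}{y}$ and $\psi=\varphi+\ell$. By compactness and homogeneity, there is $c_0>0$ such that
\begin{equation}
\label{eq:c0}
\varphi\Id+A_y\ge c_0r\Id,\qquad \psi\ge c_0r,\qquad \Hess\varphi_p(\xi,\xi)\ge c_0|\xi^\circ|^2/r,
\end{equation}
where the second inequality is the trace of the first. We also fix $\sigma>0$ such that $\mu(y)-\sigma y\in\mathcal C_p$ for all $p\in N$ and all unit vectors $y\in\nu_pN$.

\subsection{The convex hypersurface}
\label{subsect:hypersurface}
Near $N$, the hypersurface $\Sigma$ will be a rounded version of the bundle of cones $\{\varphi=0\}$. Fix a smooth convex function $\rho\colon\R\to\R$ with $\rho(s)=0$ for $s\le-1$ and $\rho(s)=s$ for $s\ge1$. Put $r_0=\tau^4$. For $\eps>0$, to be chosen last, define on $\{r\le r_0\}$ the smooth function
\[ u=\eps\,\rho(\psi/\eps-2)-\ell+\tau^{-2}r^2. \]
It equals $-\ell+\tau^{-2}r^2$ near $N$, and
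\begin{equation}
\label{eq:ubounds}
\varphi+\tau^{-2}r^2-2\eps\le u\le\varphi+\tau^{-2}r^2,
\end{equation}
with equality on the left where $\psi\ge3\eps$. At each point of the tube, let
\[ \theta=\rho'(\psi/\eps-2)\in[0,1],\qquad \mu=\theta\,\mu(\hat y)+(1-\theta)H_p\in\mathcal C_p. \]
Notice that $\theta=0$ near $N$, and that $c\le|\mu|\le C$.

\begin{lemma}
\label{lemma:u}
On $\{r\le r_0\}$ we have $\nabla u=-\mu+O(\tau^2)$ and, for $v=X+\xi$,
\[ \Hess u(v,v)\ge\ip{A_\mu X}{X}-C\tau^2|X|^2+\tfrac32\tau^{-2}|\xi|^2+c_0\theta\,|\xi^\circ|^2/r. \]
In particular, $\Hess u>\lambda|\nabla u|\Id$.
\end{lemma}
\begin{proof}
Since $\rho$ is convex,
\[ \nabla u=\theta\,\nabla\varphi-(1-\theta)\nabla\ell+2\tau^{-2}y,\qquad \Hess u\ge\theta\Hess\varphi-(1-\theta)\Hess\ell+\tau^{-2}\Hess r^2. \]
Apply Lemma~\ref{lemma:hessian} to $\varphi$ and $-\ell$, and use \eqref{eq:hessr}, \eqref{eq:c0} and $\tau^{-2}r\le\tau^2$. The error in the Hessian is $O(\tau^2|X|^2+|X||\xi|)$, and it is at most $C\tau^2|X|^2+\frac12\tau^{-2}|\xi|^2$. The last assertion follows from \eqref{eq:cone}, since $\lambda_1>\lambda$.
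\end{proof}

\begin{lemma}
\label{lemma:hypersurface}
Let $\gamma=\sigma r_0/32$. There is $r_1\in(0,r_0)$ such that, for every $\eps\le\gamma$, some $\s{G}$-invariant closed convex hypersurface $\Sigma$ with principal curvatures greater than $\lambda$ coincides with $\{u=0\}$ in the tube $\mathcal U=\{r<r_1\}$.
\end{lemma}
\begin{proof}
For each unit normal vector $\zeta\in\nu_pN$, put $\mu_\zeta=\mu(\zeta)-\sigma\zeta\in\mathcal C_p$ and
\[ w_\zeta(x)=-\ip{\mu_\zeta}{x-p}+\tfrac{\lambda_1}{2}|\mu_\zeta||x-p|^2,\qquad W=\max_\zeta w_\zeta, \]
where the maximum is taken over the whole unit normal bundle. By \eqref{eq:cone}, $W\le0$ on $N$. Taking $\zeta=\hat y$ and using Euler's identity, we get $W(p+y)\ge\varphi(y)+\sigma r$. With respect to the invariant probability measure on the unit normal bundle, let
\[ w=\frac1j\log\int e^{jw_\zeta}\,d\zeta-\frac{\sigma r_0}{8}. \]
This function is smooth and $\s{G}$-invariant, and $w\le W-\sigma r_0/8$. Since $w_\zeta(x)\ge c|x|^2-C$, it is proper, and $\{w\le0\}$ lies in a ball that does not depend on $j$. As $j\to\infty$, the first term tends to $W$ uniformly on compact sets. Choose $j$ so that $w\ge W-\sigma r_0/4$ on that ball and on $\{r\le r_0\}$.

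The gradient of $w$ is a weighted average of the gradients of the $w_\zeta$, and $\Hess w$ is at least the same average of their Hessians. Moreover,
\[ \Hess w_\zeta=\lambda_1|\mu_\zeta|\Id,\qquad |\nabla w_\zeta|^2=|\mu_\zeta|^2+2\lambda_1|\mu_\zeta|\,w_\zeta. \]
Hence, $\Hess w>0$ everywhere. On $\{w\le0\}$ we have $w_\zeta\le\sigma r_0/4$ for all $\zeta$, and therefore $\Hess w>\lambda|\nabla w|\Id$ there.

If $r_0/2\le r\le r_0$, then $w\ge\varphi+\sigma r/2\ge u+4\gamma$, by \eqref{eq:ubounds} and because $\tau^{-2}r_0\le\sigma/4$. On $N$ we have $w\le-4\gamma$. Choose $r_1<r_0/2$ such that $\varphi+\tau^{-2}r^2-w\ge3\gamma$ for $r\le r_1$. Then, $u-w\ge\gamma$ on $\mathcal U$ whenever $\eps\le\gamma$. Consequently,
\[ U=w+\gamma\,\rho\bigl((u-w)/\gamma\bigr) \]
equals $u$ on $\mathcal U$, and extends by $w$ to a smooth proper $\s{G}$-invariant function on $\R^{n+1}$. In the tube $\{r\le r_0\}$, the gradient of $U$ is a convex combination of those of $u$ and $w$, and $\Hess U$ is at least the same combination of their Hessians. Thus, $\Hess U>0$ everywhere. Since $w\le U$, we also have $\Hess U>\lambda|\nabla U|\Id$ on $\Sigma:=\{U=0\}$. Finally, $U=0$ and $\nabla U=-H\ne0$ along $N$. So $0$ is not the minimum of $U$, and $\Sigma$ is a hypersurface as required.
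\end{proof}

\subsection{The ambient metric}
We will change the Euclidean metric in $\mathcal U$ so that $N$ becomes totally umbilical, with mean curvature vector $\tau H$. The change is cut off as follows.

\begin{lemma}
\label{lemma:cutoff}
There are $r_2>0$ and a smooth function $\vartheta\colon[0,\infty)\to[0,1]$, equal to $1$ on $[0,r_2]$ and with support in $[0,r_1)$, such that $b(r):=-r\vartheta'(r)$ satisfies
\begin{equation}
\label{eq:b}
0\le b\le\tau^2,\qquad rb'\ge-b/2-r.
\end{equation}
\end{lemma}
\begin{proof}
Let $\eta\colon[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,r_1/2]$ and to $0$ on $[3r_1/4,\infty)$. The function $b_0(r)=\tau^2(1+r/s)^{-1/2}\eta(r)$ satisfies \eqref{eq:b} if $s>0$ is so small that $(1+r/s)^{-1/2}|\eta'(r)|\le1$. These inequalities persist if we multiply $b_0$ by a smooth non-decreasing function with values in $[0,1]$. Since $\int_0^\infty b_0\,dr/r=\infty$, we can choose this factor so that the product $b$ vanishes near $0$ and $\int_0^\infty b\,dr/r=1$. Put $\vartheta(r)=\int_r^\infty b(t)\,dt/t$.
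\end{proof}

We now fix $\eps=\min\{\gamma,c_0r_2/4\}$, and with it $u$ and $\Sigma$. Define
\[ S(X,Y)=\II(X,Y)-\tau\ip{X}{Y}H,\qquad \beta_{p+y}(v,w)=\ip{S(v^\top,w^\top)}{y}, \]
\[ h=2\vartheta(r)\beta,\qquad \bar g=\ip{\cdot}{\cdot}+h,\qquad \chi=1-\vartheta(r). \]
The tensor $\beta$ is smooth near $N$, with derivatives bounded independently of $\tau$, and it vanishes along $N$. Thus, $\bar g$ is a smooth $\s{G}$-invariant Riemannian metric.

At a point of $\Sigma\cap\,\mathcal U$ with $r\ge r_2$ we have $\psi\ge4\eps$, by \eqref{eq:c0}. Hence, $\theta=1$ and $\varphi=2\eps-\tau^{-2}r^2\le c_0r/2$. Using \eqref{eq:c0} again, we get $A_{\hat y}\ge\frac{c_0}{2}\Id$. Therefore,
\begin{equation}
\label{eq:transition}
\theta=1\quad\text{and}\quad\ip{S(Y,Y)}{\hat y}\ge\tfrac{c_0}{4}|Y|^2\qquad\text{on $\Sigma\cap\{r_2\le r<r_1\}$.}
\end{equation}
This is the step that uses the acuteness of the angles: the vectors $\II(Y,Y)$ have positive inner product with the rays of the cone.

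\begin{lemma}
\label{lemma:ambient}
The tensor $h$ satisfies part i) of Theorem~\ref{th:deformation}. In $\mathcal U$ we have $\Gamma=O(1)$ and
\begin{equation}
\label{eq:gamma}
\Gamma(X,Y)=-\vartheta S(X,Y)+O(\tau^2|X||Y|),
\end{equation}
with no error term along $N$. At the points of $\Sigma\cap\,\mathcal U$, every bivector $\omega$ satisfies
\begin{equation}
\label{eq:ambient}
\bar R(\omega)\ge(1-\chi^2)R^N(\omega^\top)-C\tau|\omega^\top|^2-C|\omega||\omega-\omega^\top|-C\,\frac br\,|\omega^\circ|^2.
\end{equation}
\end{lemma}
\begin{proof}
At a point of $N$ we have
\begin{equation}
\label{eq:beta}
D_e\beta(v,w)=\ip{S(v^\top,w^\top)}{e^\perp},\qquad D^2\beta(X,X;Y,Y)=-\ip{\II(X,X)}{S(Y,Y)}.
\end{equation}
The second identity comes from differentiating $\beta=0$ twice along a geodesic of $N$, which gives $D_XD_X\beta=-D_{\II(X,X)}\beta$. At $p+y$, both identities hold up to $O(r)$. Since $d\vartheta=-(b/r)\ip{\hat y}{\cdot}$ and $\beta=O(r)$, we obtain part i) of Theorem~\ref{th:deformation}, and also
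\[ D_eh(v,w)=2\vartheta\ip{S(v^\top,w^\top)}{e^\perp}+O(r+b) \]
for unit vectors $e,v,w$. By \eqref{eq:coordinates}, this gives the assertions about $\Gamma$.

Next, for every vector $v$,
\[ D_vD_vh=2\vartheta\,D_vD_v\beta+4\,d\vartheta(v)\,D_v\beta+2\Hess\vartheta(v,v)\,\beta. \]
We have $\Hess\vartheta=\vartheta''dr^2+\vartheta'\Hess r$ and $2\vartheta'+r\vartheta''=-(b+rb')/r$. By \eqref{eq:hessr} and \eqref{eq:beta},
\[ D^2h=2\vartheta D^2\beta-2\Theta+O(b), \]
where $\Theta\in S^2\nu_p^*N\otimes S^2T_p^*N$ is given, for $\xi=a\hat y+\xi^\circ$, by
\[ \Theta(\xi,\xi;Y,Y)=\frac1r\Bigl\langle S(Y,Y),\ (b+rb')\,a^2\,\hat y+2b\,a\,\xi^\circ+b\,|\xi^\circ|^2\,\hat y\Bigr\rangle. \]
Hence, $\bar R=R_0+\Theta$, where $\Theta$ is regarded as a quadratic form on $\nu_pN\otimes T_pN$, and
\[ R_0=2\vartheta L(D^2\beta)-\Gamma^\wedge+O(\tau^2) \]
is bounded. By \eqref{eq:beta}, on $\Lambda^2T_pN$ the tensor $2L(D^2\beta)$ agrees up to $O(r)$ with
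\[ X\wedge Y\mapsto\ip{\II(X,X)}{S(Y,Y)}+\ip{\II(Y,Y)}{S(X,X)}-2\ip{\II(X,Y)}{S(X,Y)}. \]
Together with \eqref{eq:gamma}, this shows that on $\Lambda^2T_pN$
\[ R_0=\II^\wedge-(\II-\vartheta S)^\wedge+O(\tau^2)=(1-\chi^2)R^N+O(\tau), \]
because $\II-\vartheta S=\chi\II+O(\tau)$. Thus, $R_0(\omega)$ is bounded below by the first three terms in \eqref{eq:ambient}.

It remains to estimate $\Theta$, which vanishes for $r\le r_2$. Write the component of $\omega$ in $\nu_pN\otimes T_pN$ as $\hat y\otimes Y+\omega^\circ$. On $\Sigma\cap\{r_2\le r<r_1\}$, by \eqref{eq:b} and \eqref{eq:transition},
\begin{align*}
\Theta(\omega)&\ge\frac1r\Bigl((b/2-r)\ip{S(Y,Y)}{\hat y}-Cb|Y||\omega^\circ|\Bigr)\\
&\ge\frac br\Bigl(\frac{c_0}{8}|Y|^2-C|Y||\omega^\circ|\Bigr)-C|Y|^2\ \ge\ -C\,\frac br\,|\omega^\circ|^2-C|Y|^2.
\end{align*}
Since $|Y|\le|\omega-\omega^\top|\le|\omega|$, this proves \eqref{eq:ambient}.
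\end{proof}

\subsection{The curvature of the hypersurface}
We can now combine the estimates above.

\begin{proof}[Proof of Theorem~\ref{th:deformation}]
Part i) is contained in Lemma~\ref{lemma:ambient}. Along $N$, the metric $\bar g$ is Euclidean and $T_p\Sigma$ is the orthogonal complement of $H_p$. By \eqref{eq:gamma}, the second fundamental form of $N$ in $(\R^{n+1},\bar g)$ is $\II-S=\tau\ip{\cdot}{\cdot}H$, which is normal to $\Sigma$. This proves ii).

In $\mathcal U$, the second fundamental form $\mathcal A$ of $\Sigma$ with respect to $\bar g$ and the inner normal is the restriction to $T\Sigma$ of
\[ \frac{\Hess u-du\circ\Gamma}{|du|_{\bar g}}. \]
By Lemmas~\ref{lemma:u} and~\ref{lemma:ambient}, $|du|_{\bar g}=|\mu|+O(\tau^2)$ and, for $v=X+\xi$,
\[ -du(\Gamma(v,v))=-\vartheta\ip{A_\mu X}{X}+\vartheta\tau\ip{H}{\mu}|X|^2+O(\tau^2|X|^2+|\xi||v|). \]
The error is at most $C\tau^2|X|^2+\frac12\tau^{-2}|\xi|^2$. Adding the estimate of Lemma~\ref{lemma:u} and using \eqref{eq:cone}, we find that $\mathcal A$ is at least the restriction to $T\Sigma$ of $B_1\oplus B_2$, where
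\[ B_1(X,X)=(\chi\lambda+\vartheta\tau\lambda-C\tau^2)|X|^2,\qquad B_2(\xi,\xi)=c\,\bigl(\tau^{-2}|\xi|^2+\theta|\xi^\circ|^2/r\bigr). \]
Since $\chi+\vartheta=1$, we have $B_1\ge\frac12\tau\lambda\Id$. In particular, $B_1\oplus B_2$ is positive definite. By the two facts in Subsection~\ref{subsect:curvature}, every $\omega\in\Lambda^2T\Sigma$ satisfies
\begin{equation}
\label{eq:gaussterm}
\mathcal A^\wedge(\omega)\ge(\chi^2\lambda^2-C\tau)|\omega^\top|^2+\frac c\tau\,|\omega-\omega^\top|^2+c\,\frac{\tau\theta}{r}\,|\omega^\circ|^2.
\end{equation}
By the Gauss equation, $R^\Sigma=\bar R+\mathcal A^\wedge$, so we add \eqref{eq:ambient} and \eqref{eq:gaussterm}. The last term of \eqref{eq:gaussterm} absorbs the last term of \eqref{eq:ambient}, because $b\le\tau^2$, and $\theta=1$ wherever $b\ne0$. Both terms are absent near $N$. Finally,
\[ C|\omega||\omega-\omega^\top|\le C'\tau|\omega^\top|^2+\frac{c}{2\tau}|\omega-\omega^\top|^2 \]
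for a constant $C'$ independent of $\tau$. This yields \eqref{eq:main}.
\end{proof}

\begin{corollary}
\label{cor:curvature}
In the setting of Theorem~\ref{th:deformation}, let $\kappa<\lambda^2$ and let $\tau$ be sufficiently small. Then, the diameter of $(\Sigma,\bar g)$ is at most $2\pi/\lambda$. Moreover, each of the following conditions holds for $(\Sigma,\bar g)$ if it holds for $N$: sectional curvature greater than $\kappa$, curvature operator greater than $\kappa$, and $\Ric_j>0$ for a given $j\le\dim N$.
\end{corollary}
\begin{proof}
With the metric induced by the Euclidean one, $\Sigma$ has diameter at most $\pi/\lambda$ by Myers' theorem. Since $h=O(\tau)$, the first claim follows. For the others we only need to consider points of $\mathcal U$.

Suppose that $\sec_N>\kappa$, and let $\kappa_1=\min\{\lambda^2,\min\sec_N\}>\kappa$. If $\omega$ is decomposable, so is $\omega^\top$. Then, \eqref{eq:main} gives $R^\Sigma(\omega)\ge(\kappa_1-C\tau)|\omega|^2$ for small $\tau$. Since $|\omega|^2=(1+O(\tau))|\omega|_{\bar g}^2$, we get $\sec_\Sigma>\kappa$. The same argument with arbitrary bivectors applies to the curvature operator.

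Suppose that $N$ has $\Ric_j>0$ and that, for a sequence $\tau\to0$, there are $\bar g$-orthonormal vectors $v,e_1,\dots,e_j$ tangent to $\Sigma$ with $\sum_iR^\Sigma(v\wedge e_i)\le0$. Passing to a subsequence, we may assume that the frames converge to an orthonormal frame at some $p\in N$, and that $\chi$ converges. By the last term of \eqref{eq:main}, each limit $v\wedge e_i$ lies in $\Lambda^2T_pN$, so the limit frame is tangent to $N$. This is impossible if $j=\dim N$. Otherwise, in the limit $(1-\chi^2)\sum_iR^N(v\wedge e_i)+j\chi^2\lambda^2\le0$, which is also impossible.
\end{proof}

\section{Acute isometric embeddings}
\label{sect:embeddings}
In this section we show that every closed Riemannian manifold admits $\lambda$-acute isometric embeddings for all $\lambda$. We rely on two forms of Nash's theorem. Firstly, every closed Riemannian $k$-manifold has a smooth isometric embedding in $\R^{(k+2)(k+3)/2}$, see \cite[p.~223]{gromovpdr}. Secondly, if a compact Lie group acts isometrically on a closed Riemannian manifold, then there is a smooth equivariant isometric embedding in a finite-dimensional orthogonal representation, see \cite{moore}.

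\subsection{Embeddings in Clifford tori}
The following construction only doubles the ambient dimension.

\begin{proposition}
\label{prop:clifford}
Let $N$ be a closed $k$-dimensional submanifold of $\R^m$, with $m\ge10k+1$. Then, for every $\lambda>0$, there is a $\lambda$-acute isometric embedding of $N$ in $\R^{2m}$.
\end{proposition}
\begin{proof}
Let $\mathcal S\subset\s{S}^{m-1}$ consist of the unit tangent vectors of $N$ and the vectors $(q-p)/|q-p|$, with $p\ne q$ in $N$. This set is compact, and it is the union of smooth images of manifolds of dimensions $2k-1$ and $2k$. By transversality, after a generic rotation of $N$ it misses every coordinate subspace of codimension $2k+1$. By compactness, there is $c_1>0$ such that
\begin{equation}
\label{eq:generic}
\text{every vector of $\mathcal S$ has at most $2k$ coordinates of absolute value less than $c_1$.}
\end{equation}
From now on, $c$ and $C$ denote positive constants that depend only on this submanifold of $\R^m$.

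For $\eps\in(0,1)$ and $t\in[1,2]^m$, consider the isometric immersion
\[ f\colon\R^m\to\C^m,\qquad f(x)=\Bigl(\frac{\eps}{t_j}\,e^{it_jx_j/\eps}\Bigr)_{j=1}^m. \]
Let $X\in T_pN$ be a unit vector, and let $B\in\R^m$ be the acceleration at $p$ of the geodesic of $N$ with velocity $X$. The second fundamental form of $f|_N$ is
\[ \II(X,X)=\Bigl(e^{it_jp_j/\eps}\bigl(iB_j-t_jX_j^2/\eps\bigr)\Bigr)_{j=1}^m,\qquad\text{so}\quad|\II(X,X)|\le C/\eps. \]
For $q\in N\setminus\{p\}$, put $d=q-p$ and $\theta_j=t_jd_j/\eps$. Then,
\begin{equation}
\label{eq:pairing}
P:=\ip{\II(X,X)}{f(q)-f(p)}=\sum_jX_j^2(1-\cos\theta_j)+\sum_jB_j\frac{\eps}{t_j}\sin\theta_j.
\end{equation}
By Remark~\ref{rem:acute}, it suffices to find $\eps$ and $t$ such that we always have
\begin{equation}
\label{eq:goal}
P>\lambda\,|\II(X,X)|\,|f(q)-f(p)|^2.
\end{equation}

Firstly, suppose that $|d|\le\eps$, so that $|\theta_j|\le2$ for all $j$. By \eqref{eq:generic}, some index $j$ has $|X_j|\ge c_1$ and $|d_j|\ge c_1|d|$. Hence, the first sum in \eqref{eq:pairing} is at least $c|d|^2/\eps^2$. The second sum is $\ip{B}{d}+O(|d|^3/\eps^2)$. Since $B$ is normal to $N$, we have $\ip{B}{d}=O(|d|^2)$, so this sum is $O(|d|^2/\eps)$. The right-hand side of \eqref{eq:goal} is at most $C\lambda|d|^2/\eps$. Thus, \eqref{eq:goal} holds for all such pairs and all $t$, provided that $\eps$ is small.

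Secondly, we consider the set $\mathcal F\subset N\times N$ of pairs with $|d|\ge\eps$. Fix $K\ge1$ and put $\delta=K\sqrt\eps$. We claim that, if $\eps$ is small enough, there is $t\in[1,2]^m$ such that
\begin{equation}
\label{eq:claim}
\text{for every $(p,q)\in\mathcal F$, at most $8k$ indices $j$ satisfy $\dist(\theta_j,2\pi\Z)<\delta$.}
\end{equation}
Choose $t$ uniformly at random. Let $\mathcal F_0\subset\mathcal F$ be a $\delta\eps$-dense subset with at most $C(\delta\eps)^{-2k}$ elements. Moving $p$ and $q$ by at most $\delta\eps$ changes each $\theta_j$ by at most $4\delta$. So, if \eqref{eq:claim} fails, some pair in $\mathcal F_0$ has $8k+1$ indices with $\dist(\theta_j,2\pi\Z)<5\delta$. By \eqref{eq:generic}, at least $6k+1$ of them satisfy $|d_j|\ge c_1\eps$. For a fixed pair and an index with $|d_j|\ge c_1\eps$, the variable $\theta_j$ is uniformly distributed on an interval of length at least $c_1$. Therefore, it lies within $5\delta$ of $2\pi\Z$ with probability at most $C\delta$. For a fixed pair, the variables $\theta_j$ are independent. Summing over the pairs in $\mathcal F_0$ and the possible sets of indices, we see that \eqref{eq:claim} fails with probability at most
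\[ C(\delta\eps)^{-2k}\delta^{6k+1}=CK^{4k+1}\sqrt\eps. \]
This is less than one for small $\eps$, which proves the claim.

Take $t$ as in \eqref{eq:claim}, and let $(p,q)\in\mathcal F$. Since $m>8k+2k$, some index $j$ has $|X_j|\ge c_1$ and $\dist(\theta_j,2\pi\Z)\ge\delta$. Hence, $P\ge(cK^2-C)\eps$. On the other hand, $|f(q)-f(p)|^2\le4m\eps^2$, so the right-hand side of \eqref{eq:goal} is at most $C\lambda\eps$. It remains to choose first $K$ large and then $\eps$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:A}]
By the Gauss equation, ii) implies i). Conversely, let $m$ be the maximum of $(k+2)(k+3)/2$ and $10k+1$, so that $2m-1=n_k$. Choose any $\lambda>0$ with $\lambda^2>\kappa$. By Nash's theorem and Proposition~\ref{prop:clifford}, $N$ has a $\lambda$-acute isometric embedding in $\R^{2m}\subset\R^{n+1}$. Now apply Theorem~\ref{th:deformation}, with $\s{G}$ trivial, and Corollary~\ref{cor:curvature}. The diameter is at most $2\pi/\lambda$, and $\lambda$ can be as large as we wish.
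\end{proof}

\subsection{Equivariant embeddings}
The generic rotation used above destroys any symmetry. Tensor powers preserve it, at the cost of the bound on the dimension.

\begin{proposition}
\label{prop:equivariant}
Let $\s{G}$ be a compact Lie group acting isometrically on a closed Riemannian manifold $N$. Then, for every $\lambda>0$, there is a $\lambda$-acute equivariant isometric embedding of $N$ in a finite-dimensional orthogonal representation of $\s{G}$.
\end{proposition}
\begin{proof}
By \cite{moore}, we may assume that $N$ is an invariant submanifold of an orthogonal representation $\R^m$, contained in a ball $\{|x|^2\le s_0\}$. We first move $N$ into a sphere. Fix $a>0$ with $4a^2s_0<1$. For large $\varrho$, there is a smooth curve $\alpha\colon[0,s_0]\to\R^2$ with
\[ |\alpha(s)|^2=\varrho^2-s+a^2s^2,\qquad|\alpha'(s)|^2=\frac{a^2(1-4a^2s)}{2-4a^2s}. \]
Indeed, the prescribed speed is positive, whereas the derivative of the prescribed radius is $O(1/\varrho)$, so we can solve for the polar angle. The map
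\[ x\mapsto\Bigl(\sqrt{1-2a^2|x|^2}\;x,\ a\,x\otimes x,\ \alpha(|x|^2)\Bigr) \]
is $\s{O}_m$-equivariant, injective on the ball, and takes values in the sphere of radius $\varrho$. Its differential preserves the orthogonality between radial and spherical directions. With $s=|x|^2$, it multiplies their squared lengths, respectively, by
\[ \frac{(1-4a^2s)^2}{1-2a^2s}+4a^2s+4s|\alpha'(s)|^2=1\qquad\text{and}\qquad(1-2a^2s)+2a^2s=1. \]
Thus, it is an isometric embedding of the ball. Its image has diameter at most $2\sqrt{s_0}$, so any two points in it have positive inner product when $\varrho$ is large. Since $\lambda$ is arbitrary, we may rescale. Hence, we may assume that $N$ lies in the unit sphere of a representation, and that $\ip{p}{q}>0$ for all $p,q\in N$.

For an integer $l\ge2$, let $f(x)=x^{\otimes l}/\sqrt l$. Then, $\ip{f(p)}{f(q)}=\ip{p}{q}^l/l$, and $f$ is an equivariant isometric immersion of the unit sphere. Let $X\in T_pN$ be a unit vector. The geodesic of $N$ with velocity $X$ has acceleration $-p+B$, where $B$ is orthogonal to $p$ and to $T_pN$. For $q\in N\setminus\{p\}$, put $t=\ip{p}{q}\in(0,1)$. Differentiating twice along the geodesic, we find that the second fundamental form of $f|_N$ satisfies $|\II(X,X)|^2=3l-2+|B|^2$ and
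\[ \ip{\II(X,X)}{f(q)-f(p)}=1-t^l+(l-1)t^{l-2}\ip{X}{q}^2+t^{l-1}\ip{B}{q}. \]
Since $\ip{B}{q}=\ip{B}{q-p}$ and $|q-p|^2=2(1-t)$, there is a constant $C$, independent of $l$, with $|\ip{B}{q}|\le C(1-t)$. Moreover, $lt^{l-1}(1-t)\le1-t^l$. Therefore,
\[ \ip{\II(X,X)}{f(q)-f(p)}\ge(1-C/l)(1-t^l)=\frac{l-C}{2}\,|f(q)-f(p)|^2. \]
As $|\II(X,X)|=O(\sqrt l)$, Remark~\ref{rem:acute} shows that $f|_N$ is a $\lambda$-acute embedding for large $l$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:B}]
Parts i) and ii) follow exactly as Theorem~\ref{th:A}, using the other two conditions in Corollary~\ref{cor:curvature}. For iii), apply Proposition~\ref{prop:equivariant} with $\s{G}=\Isom(N)$ and $\lambda^2>\kappa$. Add trivial summands to reach any larger dimension, and then use Theorem~\ref{th:deformation} and Corollary~\ref{cor:curvature}.
\end{proof}

\section{Totally geodesic projective spaces in spheres of low dimension}
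\label{sect:projective}
We now apply Theorem~\ref{th:deformation} to Veronese embeddings and to one of their projections.

\subsection{Projective planes}
Consider the Jordan algebra of Hermitian $3\times3$ matrices over $\F$, with the inner product $\tr(x\circ y)$. The Veronese embedding realizes $\F\s{P}^2$, with its symmetric metric, as the set $N$ of idempotents of trace one, see \cite{sakamoto,atiyah}. It lies in the affine hyperplane of matrices of trace one, which has dimension $3d+2$. The group in Table~\ref{table:planes} acts orthogonally on this hyperplane, with $\Id/3$ as origin, and it is transitive on the unit tangent bundle of $N$.

\begin{lemma}
\label{lemma:veronese}
The Veronese embedding of $\F\s{P}^2$ in $\R^{3d+2}$ is acute.
\end{lemma}
\begin{proof}
By transitivity, it is enough to consider the geodesic $s\mapsto xx^t$, with $x=(\cos s,\sin s,0)^t$, at the point $p=\operatorname{diag}(1,0,0)$. For its unit tangent vector $X$ we have $\II(X,X)=\operatorname{diag}(-1,1,0)$. The diagonal entries of any $q\in N$ are non-negative, so
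\[ \ip{\II(X,X)}{q-p}=1-q_{11}+q_{22}\ge1-q_{11}=\tfrac12|q-p|^2. \]
Hence, $\ip{\II(X,X)}{z}\ge1$ for all $z\in Z_p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:C}]
For $n\ge3d+1$, the metric is provided by Lemma~\ref{lemma:veronese}, Remark~\ref{rem:acute}, Theorem~\ref{th:deformation} and Corollary~\ref{cor:curvature} with $\kappa=0$. Conversely, if $\F\s{P}^2$ is totally geodesic in a positively curved $\s{S}^n$ with $n\le3d$, then the inclusion is $(d+1)$-connected by \eqref{eq:wilking}. This is impossible, since $\pi_d(\F\s{P}^2)\ne0=\pi_d(\s{S}^n)$.
\end{proof}

\subsection{The three-dimensional real projective space}
The Veronese embedding of $\R\s{P}^3$ lies in $\R^9$, so we have to remove one coordinate. The projection that we use is only weakly acute, and its induced metric has some negative curvature. A small perturbation repairs the first defect, and a Cheeger deformation \cite{cheeger} repairs the second.

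Let $\R\s{P}^3$ be the quotient of the unit sphere of $\C^2$ by $\pm1$, and define $f_\delta\colon\R\s{P}^3\to\C^4$ by
\[ f_\delta(z,w)=\tfrac12\Bigl((1-\delta|w|^2)z^2,\ (1-\delta|z|^2)w^2,\ \sqrt2\,zw,\ \sqrt2\,z\bar w\Bigr). \]
This map is equivariant with respect to the action $(z,w)\mapsto(e^{i\alpha}z,e^{i\beta}w)$ of $\s{T}^2$ and an orthogonal action on $\C^4$. It is also equivariant with respect to the interchange of $z$ and $w$. Put $a(z,w)=|z|^2-|w|^2$. For unit vectors $x,x'\in\C^2=\R^4$, a direct expansion gives
\begin{equation}
\label{eq:kernel}
\ip{f_0(x)}{f_0(x')}=\tfrac12\ip{x}{x'}^2-\tfrac18\bigl(1+a(x)a(x')\bigr).
\end{equation}
Thus, the quadratic map $V=(f_0,a/\sqrt8)$ is an isometric immersion of the unit sphere in $\R^9$. In the coordinates $(z,w)=(e^{i\alpha}\cos t,e^{i\beta}\sin t)$ we have $a=\cos2t$, and the metric induced by $f_0$ is
\begin{equation}
\label{eq:metric}
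E\,dt^2+\cos^2t\,d\alpha^2+\sin^2t\,d\beta^2,\qquad E=\tfrac12(1+a^2).
\end{equation}
It differs from the round metric by $da^2/8$ and is at least one half of it. In particular, $f_\delta$ is an immersion for small $\delta$.

\begin{lemma}
\label{lemma:rp3acute}
For all sufficiently small $\delta>0$, the map $f_\delta$ is an acute embedding.
\end{lemma}
\begin{proof}
Let $p,X,Y\in\R^4$ be unit vectors with $X,Y\perp p$, and let $q=\cos s\,p+\sin s\,Y$, with $s\in(0,\pi/2]$. Every point of $\R\s{P}^3$ other than $p$ is of this form. Denote by $\II_\delta$ the second fundamental form of $f_\delta$, and put
\[ \Phi_\delta(p,X,Y,s)=\frac{\ip{\II_\delta(X,X)}{f_\delta(q)-f_\delta(p)}}{\sin^2s}. \]
This function extends smoothly to $s=0$, with value $\frac12\ip{\II_\delta(X,X)}{\II_\delta(Y,Y)}$. Its domain is then compact, and we must show that $\Phi_\delta>0$. For this, it suffices to check that $\Phi_0\ge0$, and that $\partial\Phi_\delta/\partial\delta>0$ at $\delta=0$ on the zero set of $\Phi_0$.

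Since $V$ is quadratic, its second fundamental form is $\II_V(X,X)=2(V(X)-V(p))$, and
\[ V(q)-V(p)=\sin s\cos s\,dV_p(Y)+\tfrac12\sin^2s\,\II_V(Y,Y). \]
Let $e$ be the last coordinate vector of $\R^9$, and let $e^\perp$ be its component normal to $V$ at $p$. With $a=a(p)$, Equation~\eqref{eq:kernel} gives
\[ \ip{\II_V(X,X)}{\II_V(Y,Y)}=2+2\ip{X}{Y}^2,\qquad\ip{\II_V(X,X)}{e}=\frac{a(X)-a}{\sqrt2}, \]
and $|e^\perp|^2=1-|\nabla a|^2/8=(1+a^2)/2$. The normal space of $f_0$ is the orthogonal complement of $e^\perp$ in the normal space of $V$, and $\II_0$ is the projection of $\II_V$ onto it. Consequently,
\[ \Phi_0=\tfrac12\ip{\II_0(X,X)}{\II_V(Y,Y)}=1+\ip{X}{Y}^2-\frac{(a(X)-a)(a(Y)-a)}{2(1+a^2)}. \]
The numerator is at most $(1+|a|)^2\le2(1+a^2)$. Hence, $\Phi_0\ge0$, with equality exactly when $|a|=1$, $a(X)=a(Y)=-a$ and $X\perp Y$.

Up to the symmetries of $f_\delta$, this means that $p=(1,0)$, $X=(0,1)$ and $Y=(0,\pm i)$. At this point, the curve $f_\delta(\cos s,\sin s)$ has acceleration $(-1-\delta,\,1-\delta,\,0,\,0)$. This vector is normal to $f_\delta$, so it equals $\II_\delta(X,X)$. The first two coordinates of $f_\delta(q)-f_\delta(p)$ are $-\frac12\sin^2s\,(1+\delta\cos^2s)$ and $-\frac12\sin^2s\,(1-\delta\cos^2s)$. Therefore, $\Phi_\delta=\delta(1+\cos^2s)$, whose derivative with respect to $\delta$ is positive.
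\end{proof}

Let us recall the Cheeger deformation of a Riemannian manifold $(M,g)$ with an isometric action of $\s{T}^2$. Let $K_1,K_2$ be the Killing fields corresponding to $\partial_\alpha,\partial_\beta$, let $P$ be their Gram matrix, and let $\Omega$ be the $\R^2$-valued $2$-form with components $d(g(K_i,\cdot))$. Equip $\s{T}^2$ with the metric $\frac12(d\alpha^2+d\beta^2)$. The quotient of $M\times\s{T}^2$ by the diagonal action is diffeomorphic to $M$, and we denote its metric by $\check g$. The horizontal spaces of this submersion project isomorphically onto the tangent spaces of $M$, and the vertical Killing fields have Gram matrix $P+\frac12\Id$. By O'Neill's formula \cite{oneill}, $\check g$ has positive sectional curvature if and only if $R^M+\mathcal O^M$ is positive on non-zero decomposable bivectors, where
\[ \mathcal O^M(\omega)=\tfrac34\bigl\langle(P+\tfrac12\Id)^{-1}\Omega(\omega),\Omega(\omega)\bigr\rangle\ge0. \]
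Furthermore, an invariant totally geodesic submanifold $N$ of $(M,g)$ is totally geodesic in $(M,\check g)$, because $N\times\s{T}^2$ is totally geodesic and is a union of fibers.

\begin{lemma}
\label{lemma:cheeger}
For all sufficiently small $\delta$, the submanifold $N=f_\delta(\R\s{P}^3)$ satisfies $(R^N+\mathcal O^N)(\omega)\ge\frac12|\omega|^2$ for every bivector $\omega$.
\end{lemma}
\begin{proof}
By continuity, it is enough to show that $R^N+\mathcal O^N\ge1$ for the metric \eqref{eq:metric} and $t\in(0,\pi/2)$. Let $e_t,e_\alpha,e_\beta$ be the unit vectors in the coordinate directions. Both quadratic forms are diagonal in the basis $e_\alpha\wedge e_\beta$, $e_t\wedge e_\alpha$, $e_t\wedge e_\beta$. We have $R^N(e_\alpha\wedge e_\beta)=1/E$, and
\[ R^N(e_t\wedge e_\beta)=\frac1E\Bigl(1-\frac{4a\cos^2t}{1+a^2}\Bigr)\ge\frac{1-2\cos^2t}{E},\qquad \mathcal O^N(e_t\wedge e_\beta)=\frac{3\cos^2t}{E(\sin^2t+\frac12)}\ge\frac{2\cos^2t}{E}. \]
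The bivector $e_t\wedge e_\alpha$ is handled by the symmetry $t\mapsto\pi/2-t$. Thus, all the eigenvalues of $R^N+\mathcal O^N$ are at least $1/E\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:D}]
Fix $\delta>0$ as in Lemmas~\ref{lemma:rp3acute} and~\ref{lemma:cheeger}. Then, $N=f_\delta(\R\s{P}^3)\subset\R^8\subset\R^{n+1}$ is $\lambda$-acute for some $\lambda>0$. Let $(\Sigma,\bar g)$ be given by Theorem~\ref{th:deformation}, for the action of $\s{T}^2$. The submanifold $N$ is totally geodesic in the Cheeger deformation of $(\Sigma,\bar g)$. Hence, it remains to show that $R^\Sigma+\mathcal O^\Sigma$ is positive definite for small $\tau$. This is clear outside $\mathcal U$.

The fields $K_i$ are restrictions of linear vector fields on $\R^{n+1}$. So, the components of $\Omega^\Sigma$ are the restrictions to $\Sigma$ of the $2$-forms
\[ d\ip{K_i}{\cdot}+d\bigl(h(K_i,\cdot)\bigr). \]
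The first summand has constant coefficients, and its restriction to $T_pN$ is the corresponding component of $\Omega^N$. By part i) of Theorem~\ref{th:deformation}, the second summand is bounded, and at $p+y\in\mathcal U$ its restriction to $T_pN$ is $O(\tau)$. The Gram matrices at $p+y$ and at $p$ also differ by $O(\tau)$. Therefore,
\[ \mathcal O^\Sigma(\omega)\ge\mathcal O^N(\omega^\top)-C\tau|\omega|^2-C|\omega||\omega-\omega^\top|, \]
with $C$ independent of $\tau$. We add this to \eqref{eq:main}, and use $\mathcal O^N\ge(1-\chi^2)\mathcal O^N$ and Lemma~\ref{lemma:cheeger}. After enlarging $C$, we obtain
\[ (R^\Sigma+\mathcal O^\Sigma)(\omega)\ge\min\{\tfrac12,\lambda^2\}\,|\omega^\top|^2+\frac{1}{C\tau}|\omega-\omega^\top|^2-C\tau|\omega|^2-C|\omega||\omega-\omega^\top|. \]
For small $\tau$, the right-hand side is positive for every $\omega\ne0$.
\end{proof}

\end{document}
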